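\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Completeness of Bochner--flat Einstein manifolds]{Completeness of compact Bochner--flat Einstein manifolds of Lorentz type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} We prove that a compact K\"ahler manifold of complex signature $(m-1,1)$ with constant holomorphic sectional curvature is geodesically complete. This is the hermitian counterpart of the theorems of Carri\`ere and Klingler on Lorentz manifolds. The flat case is the conjecture of Markus for linear holonomy in $U(m-1,1)$. We deduce that there are no compact examples of positive curvature.

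\section{Introduction}

The local geometry of Bochner-flat K\"ahler manifolds is well understood. Bryant classified the local types \cite{bryant}, David realised all of them, in complex dimension at least three, on cones over flat CR manifolds \cite{david}, and Bolsinov and Rosemann gave normal forms in every signature \cite{br}. For definite metrics the global theory is also settled: a compact Bochner-flat K\"ahler manifold is a quotient of a symmetric space \cite{kam}, \cite{bryant}. The passage from local to global uses the fact that a compact Riemannian manifold is complete.

For indefinite metrics this fact is not available, and the difficulty is already present for the Einstein Bochner-flat metrics, that is, those of constant holomorphic sectional curvature. In this paper we resolve it for these metrics in the first indefinite signature. A \emph{Hermite--Lorentz manifold} is a complex manifold of dimension $m\geq 2$ with a pseudo-K\"ahler metric of complex signature $(m-1,1)$. We prove the following:

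\begin{thm}\label{main}
A compact Hermite--Lorentz manifold of constant holomorphic sectional curvature is geodesically complete.
\end{thm}

\begin{cor}\label{cor}
Let $M$ be a compact connected Hermite--Lorentz manifold of constant holomorphic sectional curvature $c$. Then $c\leq 0$. If $c=0$, then $M$ is a quotient of $\C^{m-1,1}$ by a virtually polycyclic group. If $c<0$, then $M$ is a quotient of the space of timelike lines in $\C^{m-1,2}$.
\end{cor}

For real Lorentz manifolds of constant curvature, completeness was proved by Carri\`ere \cite{car} in the flat case and by Klingler \cite{kl} in general. Carri\`ere's theorem is a case of the conjecture of Markus, which states that a compact affine manifold with a parallel volume form is complete. Their method does not reach the real signature $(2m-2,2)$. Tholozan \cite{tho} proved the flat case of Theorem \ref{main} under the assumption that $M$ is \emph{Kleinian}, i.e.\ a quotient of an open subset of the model. The recent work \cite{dgh} on flat metrics of real signature $(2,2)$ makes the same assumption. For $m=2$ one can appeal to the classification of affine and projective surfaces \cite{kl2}. We make no assumption on the dimension, the developing map or the holonomy, and for $m\geq3$ we know of no earlier proof in this generality for any value of $c$.

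Our starting point is Carri\`ere's observation that, near the end of an incomplete geodesic, the translates of a small ball flatten onto a null hyperplane. In the real case such hyperplanes separate, which makes the universal cover convex. Complex hyperplanes do not separate, and the developing map could wind around them. We replace convexity by a differential inequality for the Hartogs radius of timelike discs, in the spirit of Oka's theorem on the boundary distance. In non-zero curvature we work on the K\"ahler cone of the Sasaki circle bundle of the model, which is flat. A maximum principle, reminiscent of Kiselman's minimum principle \cite{kis}, shows that the obstructing hyperplanes are in special position. An argument of constant rank type (compare \cite{cf}) then leads to a cohomological contradiction.

The paper is organised as follows. Section \ref{basic} fixes the notation and recalls the results we need. In Section \ref{stop} we prove the differential inequality, and in Section \ref{maxp} the maximum principle. Section \ref{span} studies the span of the obstructing hyperplanes. Theorem \ref{main} is proved in Section \ref{cases}, one sign of the curvature at a time. The last Section contains examples.\\

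\textit{Key words and phrases:} Bochner-flat K\"ahler manifolds, Hermite--Lorentz manifolds, geodesic completeness, Markus conjecture.

\textit{Mathematics Subject Classification:} 53C55, 53C50, 57M50.

\section{Notations and earlier results}\label{basic}

\subsection{The models and their cones}
From now on $M$ is a compact connected Hermite--Lorentz manifold, with K\"ahler form $\omega$ and holomorphic sectional curvature $4\eps$, where $\eps\in\{0,1,-1\}$. Let $W$ be a complex vector space with a hermitian form $(\cdot,\cdot)$, linear in the first argument, of signature
$$(m-1,1)\ \text{ if }\eps=0,\qquad (m,1)\ \text{ if }\eps=1,\qquad (m-1,2)\ \text{ if }\eps=-1 .$$
A non-zero vector $w$ is \emph{timelike}, \emph{null} or \emph{causal} if $(w,w)<0$, $=0$ or $\leq0$ respectively. If $\eps=0$ we put $\XX=\Omega=W$. Otherwise we put
$$\Omega=\{x\in W:\ \eps(x,x)>0\},\qquad \XX=\Omega/\C^{*}.$$
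For $\eps\neq 0$ we call $x$ \emph{normalised} if $(x,x)=\eps$. The tangent space of $\XX$ at $[x]$ is then $x^{\perp}$, with the induced form. For $\eps=0$ every point is normalised, and we agree that $x^{\perp}=W$ for a base point $x$. The space $\XX$ is complete and simply connected, and $M$ is locally isomorphic to it \cite{barros}. Hence there is a developing map $\widetilde M\to\XX$.

Let $X\to\widetilde M$ be the pull-back of $\Omega\to\XX$, and let $D:X\to\Omega$ be the induced local biholomorphism. If $\eps=0$, let $\Gamma=\pi_1(M)$. Otherwise let $\Gamma$ be the group of automorphisms of $X$ which cover a deck transformation and correspond, under $D$, to an element of $\C^*\cdot U(W)$. In all cases $\Gamma$ acts properly on $X$, with quotient $M$.\\

\textbf{Conventions:} In formulas we write $x$ for $D(x)$. A convex set $C\ni D(x)$ \emph{lifts at} $x\in X$ if $C\subset\Omega$ and $D$ has a continuous inverse on $C$ which sends $D(x)$ to $x$. Two lifts of convex sets which agree at one point agree on the whole intersection. We fix an auxiliary euclidean norm on $W$. A \emph{null hyperplane} is a set
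$$H=\{\ell=0\},\qquad \ell=(\cdot,a)+b,$$
where $a$ is null and $b\in\C$, with $b=0$ if $\eps\neq0$. We call $a$ a \emph{normal} of $H$.

\begin{lem}\label{timelike}
If all timelike geodesics of $M$ are complete, then $\widetilde M\to\XX$ is an isomorphism.
\end{lem}

\begin{proof}
Suppose that an open coordinate ball, with compact closure in a chart of $\XX$, lifts to $\widetilde M$. Each point $y$ of its boundary is the end of a timelike geodesic arc which lies in the ball. The lift of this arc converges, so the lift of the ball extends to a neighbourhood of $y$. By compactness a larger concentric ball lifts. It follows that a coordinate ball lifts at every preimage of its centre. Thus the developing map is a covering.
\end{proof}

\subsection{Cohomological obstructions}
For $\eps=0$ we shall use a theorem of Goldman and Hirsch \cite{gh}: \emph{the affine holonomy of a compact affine manifold with a parallel volume form preserves no proper real affine subspace.} For $\eps\neq0$ we need the following standard substitute.

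\begin{lem}\label{chern}
Let $\eps\neq0$. Then $M$ has no continuous vector field without zeros. Moreover, there is no $\Gamma$-invariant complex subspace $0\neq K\subsetneq W$ which is disjoint from $D(X)$.
\end{lem}

\begin{proof}
Let $L$ be the tautological line bundle of $\XX$ and let $K$ be an invariant subspace of codimension $s$. The bundle $\mathrm{Hom}(L,W/K)$ induces a bundle on $M$ whose curvature is a non-zero constant multiple of $\omega\otimes\mathrm{Id}$. Its total Chern class is therefore $(1+\lambda[\omega])^s$, with $\lambda\neq0$. Note that $[\omega]^m\neq0$. For $K=0$ the bundle is $TM\oplus\C$, so $c_m(TM)\neq0$. For $1\leq s\leq m$ its top Chern class is non-zero, so its tautological section vanishes somewhere.
\end{proof}

\subsection{Semiconvex functions}
A function $u$ is \emph{semiconvex} if, in local coordinates, it becomes convex after adding a multiple of the square of the norm. We recall some standard facts \cite{clarke}, \cite{cil}. Such a function is locally Lipschitz and has a second order Taylor expansion at almost every point. Its one-sided directional derivatives at $p$ form the support function of the subdifferential $\partial u(p)$. This set is the convex hull of the limits of $du$ at nearby points of differentiability, and its graph is closed. If the restriction of $u$ to a submanifold has a local minimum at $p$, then some element of $\partial u(p)$ vanishes on the tangent space of the submanifold. At a local maximum, all elements do.

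Let $u$ be an upper semicontinuous function of one variable, and suppose that every $C^2$ function $\varphi$ which touches $u$ from above satisfies $\varphi''\geq -C$ at the point of contact. Then $u+Ct^2/2$ is convex. In the plane, the corresponding condition $\Delta\varphi\geq0$ implies that $u$ is subharmonic.

\section{Stopping hyperplanes; the differential inequality}\label{stop}

The next Lemma is the idea which we take from \cite{car} and \cite{kl}.

\begin{lem}\label{balls}
For every compact set $Q\subset\Omega$ there is $\eta>0$ with the following property. Each $z\in D^{-1}(Q)$ is the centre of a ball of radius $\eta$ in a null hyperplane $H_z$, and this ball lifts at $z$. If $z$ leaves every compact subset of $X$, then so does the lifted ball.
\end{lem}

\begin{proof}
Choose a compact set $X_0$ of normalised points with $\Gamma X_0=X$. Choose $\eta_0$ such that the closed $\eta_0$-balls about the points of $X_0$ lift. Their lifts fill a compact set $X_1$. Write $z=\gamma z_0$ with $z_0\in X_0$.

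An element of $U(m-1,1)$ has the form $k\,\mathrm{diag}(e^{t},1,\dots,1,e^{-t})\,k'$, where $t\geq0$, the factors $k,k'$ lie in a fixed compact group, and the first $m-1$ basis vectors span a null hyperplane. Hence the image of a ball contains a ball of comparable radius in a null hyperplane. If $\eps=0$, we apply this to the linear part of $\gamma$. If $\eps\neq0$, then $\gamma$ acts on $W$ as $\lambda g_1gg_2$, where $\lambda\in\C^*$ and $g_1,g_2\in U(W)$ stay in compact sets, and $g\in U(W)$ fixes a given normalised vector $x_*$. We apply the same remark to $g|_{x_*^\perp}$ and add the line $\C x_*$.

In both cases the lifted ball lies in $\gamma X_1$. The last claim follows because $\Gamma$ acts properly.
\end{proof}

A \emph{probe} is a pair $p=(x,A)$, where $x\in X$ and $A:\C^d\to W$ is injective and linear. Let $B_r\subset\C^d$ be the open ball of radius $r$. We define
$$R(p)=\sup\{r:\ x+A(B_r)\text{ lifts at }x\},\qquad u(p)=-\log R(p).$$
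The function $u$ is upper semicontinuous, and the lifts depend continuously on $p$. We call $p$ \emph{transverse} if no null hyperplane contains $x+A(\C^d)$. We call it \emph{regular} if, in addition, $R(p)<\infty$ and $x+A(\overline B_{R(p)})\subset\Omega$. For a null hyperplane $H=\{\ell=0\}$ with normal $a$, put
\begin{equation}\label{uH}
u_H(p)=\log\|(A\,\cdot,a)\|-\log|\ell(x)| ,
\end{equation}
where the norm is that of linear forms on $\C^d$. Thus $e^{-u_H(p)}$ is the radius at which $x+A(B_r)$ reaches $H$.

Let $p$ be regular. As in Lemma \ref{timelike}, there is $\xi$ with $|\xi|=R(p)$ such that the lift $\sigma(s)$ of $x+sA\xi$ leaves every compact set as $s\to1$. Choose $s_k\to1$ such that the hyperplanes $H_k=H_{\sigma(s_k)}$ converge, and denote by $\Delta_k\subset X$ the lifted balls of Lemma \ref{balls}. The limit $H$ is a null hyperplane through $y=x+A\xi$. We say that $H$ \emph{stops} $p$.

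\begin{lem}\label{touch}
Suppose that $H$ stops the regular probe $p$. Then $u_H(p)=u(p)$. Let $p(t)$ be a smooth curve of probes with $p(0)=p$, let $\varphi$ be a $C^2$ function with $\varphi(0)=u(p)$, and put $g(t)=u_H(p(t))-\varphi(t)$.
\begin{enumerate}
\item If $u(p(t))\leq\varphi(t)$ for small $t\geq0$, then $g'(0)\leq0$.
\item If $u(p(t))\leq\varphi(t)$ for small $|t|$, then $g'(0)=0$ and $g''(0)\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $C=x+A(B_{R(p)})$. If $H$ meets $C$, then it does so at a point $y'$ within distance $\eta/2$ of $y$. By transversality there are points $y'_k\in H_k\cap C$ which converge to $y'$. The segment from $D\sigma(s_k)$ to $y_k'$ lies both in $C$ and in $D(\Delta_k)$. Hence $\Delta_k$ contains the lift of $y'_k$ given by $C$. These lifts converge, which contradicts Lemma \ref{balls}. So $H$ is tangent to $C$ at $y$, and $u_H(p)=u(p)$.

The functions $g_k(t)=u_{H_k}(p(t))-\varphi(t)$ converge to $g$ in $C^2$ near $0$. Also $g_k(0)>0$, because $H_k$ meets $C$. Suppose that (1) or (2) fails. Then, for every small $\delta>0$, there is $c>0$ with the following property: for large $k$ we can choose $t_k=\pm\delta$ (with $t_k=\delta$ in case (1)) such that $g_k$ increases as $t$ goes from $0$ to $t_k$, and $g_k(t_k)\geq c$. Indeed, either $g'(0)\neq0$, or the $g_k$ are uniformly convex near $0$.

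Write $p(t)=(x(t),A(t))$. Let $y_k(t)=x(t)+A(t)\xi_k(t)$ be the point of $H_k$ for which $|\xi_k(t)|$ is minimal. For $t$ between $0$ and $t_k$,
$$|\xi_k(t)|=e^{-\varphi(t)-g_k(t)}<e^{-\varphi(t)}\leq R(p(t)).$$
Therefore the probes $p(t)$ provide a continuous lift $\tilde y_k(t)$ of $y_k(t)$. If $\delta$ is small and $k$ is large, the path $y_k$ stays close to $y$, hence in $D(\Delta_k)$. The segment argument above gives $\tilde y_k(0)\in\Delta_k$. By uniqueness of lifts, $\tilde y_k(t_k)\in\Delta_k$. But $|\xi_k(t_k)|\leq e^{-c}e^{-\varphi(\pm\delta)}$, so the points $\tilde y_k(t_k)$ lie in a fixed compact set. This again contradicts Lemma \ref{balls}.
\end{proof}

\begin{prop}\label{semi}
Let $P$ be a manifold which parametrises a smooth family of transverse probes $(x,A)$. Let $c\in\R$ be such that $x+A(\overline B_{e^{-c}})\subset\Omega$ for all of them. Then $\max(u,c)$ is semiconvex on $P$.

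Suppose that $u(p)>c$, and call $H$ \emph{active} at $p$ if it is a limit of hyperplanes which stop probes $p_j\in P$ with $p_j\to p$. Then $u_H(p)=u(p)$ for every active $H$, and $\partial u(p)$ is the convex hull of the differentials $du_H$ of the active hyperplanes. If $u$ has a second order Taylor expansion at $p$ and $H$ stops $p$, then $du=du_H$ and $D^2u\geq D^2u_H$ at $p$.
\end{prop}

\begin{proof}
Probes with $u>c$ are regular. As such a probe varies in a compact subset of $P$, its stopping hyperplanes meet a fixed compact set, and $u_H(p)=u(p)$ stays in a compact interval. So the functions $u_H$ are uniformly bounded in $C^2$ near these probes. By Lemma \ref{touch}(2), a function which touches $\max(u,c)$ from above along a coordinate line has second derivative at least $-C$. Where $\max(u,c)=c$ this is trivial. Semiconvexity follows.

Lemma \ref{touch}(1) shows that $du_H\in\partial u(p)$ whenever $H$ stops $p$. This gives the description of $\partial u(p)$. For the last claim, apply Lemma \ref{touch}(2) on lines through $p$, taking for $\varphi$ the Taylor polynomial plus a small multiple of $t^2$.
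\end{proof}

\section{The maximum principle}\label{maxp}

For $x\in X$, let $\T_x\subset W$ be the set of vectors whose orthogonal projection to $x^\perp$ is timelike. For $w\in\T_x$ the one-dimensional probe $(x,w)$ is transverse, because a null vector of $x^\perp$ is not orthogonal to a timelike one. Put
$$F(x,w)=1/R(x,w),\qquad\text{so that}\qquad F(x,\lambda w)=|\lambda|F(x,w).$$
The function $e^{u_H(x,w)}=|(w,a)|/|\ell(x)|$ is convex in $w$. Lemma \ref{touch} and Proposition \ref{semi} therefore give the following.

If $\eps\leq0$, the whole line $x+\C w$ lies in $\Omega$. Then $F$ is continuous, it is locally Lipschitz where it is positive, and $F(x,\cdot)$ is convex along every segment in $\T_x$.

If $\eps=1$, we only consider $F$ for $x$ normalised and $w\in x^\perp$. Then $F(x,w)\geq|(w,w)|^{1/2}$, and $F$ is continuous. Where this inequality is strict, $(x,w)$ is regular, $F$ is locally Lipschitz and $F(x,\cdot)$ is convex along segments.

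For $x$ normalised, let $f_x(v)=F(x,v)$, where $v\in x^\perp$ and $(v,v)=-1$. This is a function on the complex hyperbolic space of timelike lines of $x^\perp$. Put $\kappa=1$ if $\eps=1$, and $\kappa=0$ otherwise. Then $f_x\geq\kappa$. By Lemma \ref{timelike}, $M$ is complete if $f_x\equiv\kappa$ for all $x$. The goal of this Section is the following weaker statement.

\begin{prop}\label{inf}
For every normalised $x$, we have $\inf f_x=\kappa$.
\end{prop}

\begin{proof}
Let $\Y$ be the symmetric space of maximal negative definite subspaces $q\subset W$. These are lines if $\eps\geq0$ and planes if $\eps=-1$. It is a Hadamard manifold. A pair $(x,q)$ defines a transverse probe, in which $A$ is an isometry onto $(q,-(\cdot,\cdot))$. By (\ref{uH}),
$$u_H(x,q)=\beta_a(q)-\log|\ell(x)|,\qquad \beta_a(q)=\tfrac12\log|(a_q,a_q)|,$$
where $a_q$ is the orthogonal projection of $a$ on $q$. Along a geodesic of $\Y$, the function $e^{2\beta_a}$ is a sum of exponentials with non-negative coefficients, so $\beta_a$ is convex. If $\eps=0$, it is a Busemann function of the complex hyperbolic space, and
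\begin{equation}\label{buse}
|d\beta_a|=1,\qquad \mathrm{Hess}\,\beta_a(\xi,\xi)\geq|\xi|^2-d\beta_a(\xi)^2 .
\end{equation}

Let $\Y_x$ be $\Y$ if $\eps=0$, the set of $q\perp x$ if $\eps=1$, and the set of $q\ni x$ if $\eps=-1$. It is totally geodesic, and we identify it with the space of timelike lines of $x^\perp$. For $x$ normalised we have, on $\Y_x$,
$$u=\log f_x\quad(\eps\geq0),\qquad u=\tfrac12\log(1+f_x^2)\quad(\eps=-1).$$
The second formula holds because the ball of radius $r\leq1$ about $x$ in $\mathrm{Span}\{x,v\}$ projects onto the disc $\{[x+\tau v]:|\tau|<r/\sqrt{1-r^2}\}$. Define
$$\Phi(x)=\inf_{\Y_x}u(x,\cdot)\quad(\eps=0),\qquad
\Phi(x)=\inf_{\Y_x}u(x,\cdot)+\tfrac12\log|(x,x)|\quad(\eps\neq0).$$
This function is upper semicontinuous and $\Gamma$-invariant. It attains its maximum $\Phi_0$ at a normalised point $x_0$. Suppose that the Proposition is false. Then $\inf f_{x_0}>\kappa$. Thus $\Phi_0$ is finite, and it is positive if $\eps\neq0$.\\

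\emph{Step 1: the minimisers.} A geodesic of $\Y_x$ has the form $v_t=v\cosh t+v'\sinh t$, and $|(v_t,a)|''\geq|(v_t,a)|$. By Lemma \ref{touch}, $f_x$ is convex along geodesics, and $f_x''\geq f_x$ in the viscosity sense where $f_x>\kappa$. Hence $f_{x_0}$ is uniformly convex, and it has a unique minimum $q_0$. By continuity, for $x$ near $x_0$ the function $f_x$ has a unique minimum $q(x)\in\Y_x$, which depends continuously on $x$.

Proposition \ref{semi} applies to a neighbourhood of $p_0=(x_0,q_0)$ in $X\times\Y$. After shrinking this neighbourhood, all its probes are regular, and $u$ is semiconvex on it and geodesically convex in $q$. There are hyperplanes $H_i$ active at $p_0$, with normals $a_i$, and a convex combination
\begin{equation}\label{zeta}
\zeta=\sum_i\mu_i\,du_{H_i}\in\partial u(p_0)
\end{equation}
which vanishes on $T_{q_0}\Y_{x_0}$.\\

\emph{Step 2: $q_0$ is a local minimum of $u(x_0,\cdot)$ on $\Y$.} This is clear if $\eps=0$, so let $\eps\neq0$. For $h\in x_0^\perp$, let $g_t\in U(W)$ be the flow of the skew-hermitian operator
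\begin{equation}\label{transv}
x_0\mapsto h,\qquad y\mapsto-\eps(y,h)x_0\quad(y\in x_0^\perp).
\end{equation}
Let $\xi_h$ be the tangent vector of the curve $g_tp_0$ at $t=0$. We claim that $\zeta(\xi_h)=0$. Write $q(g_tx_0)=g_t\exp(k_t)$, where $k_t\in T_{q_0}\Y_{x_0}$ tends to $0$ with $t$. Consider the curve $s\mapsto(g_{st}x_0,\,g_{st}\exp(sk_t))$, $0\leq s\leq1$. Since $\beta_a$ is convex, the second derivative of $u_H$ along this curve is at least $-C(t^2+|t||k_t|)$, for the hyperplanes which stop its points. By Lemma \ref{touch} the same bound holds for $u$. The initial derivative of $u$ is at least $t\zeta(\xi_h)$. Therefore
$$\Phi_0\geq\Phi(g_tx_0)\geq\Phi_0+t\,\zeta(\xi_h)-o(|t|),$$
and the claim follows.

Now let $h\in q_0$ if $\eps=1$, and $h\in q_0^\perp$ if $\eps=-1$. For such $h$, the vectors $\nu_h=\frac{d}{dt}\big|_{t=0}\,g_tq_0$ span a complement of $T_{q_0}\Y_{x_0}$ in $T_{q_0}\Y$. Scale the normals so that $(x_0,a_i)=1$. Then $\beta_{a_i}(q_0)=\Phi_0$ for all $i$, and a direct differentiation gives
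$$d\beta_{a_i}(\nu_h)=e^{-2\Phi_0}\re(h,a_i),\qquad du_{H_i}(\xi_h)=(e^{-2\Phi_0}-1)\re(h,a_i).$$
As $\Phi_0>0$, the claim gives $\sum_i\mu_i\re(h,a_i)=0$. So $\zeta$ vanishes on $T_{q_0}\Y$, and Step 2 follows from the convexity of $u(x_0,\cdot)$.\\

\emph{Step 3: harmonic discs.} Let $h\in x_0^\perp$, and put $x(\lambda)=x_0+\lambda h$ for $|\lambda|\leq r$, with $r$ small. Let $\hat q$ be the harmonic map from this disc to $\Y$ with boundary values $q(x(\lambda))$. It exists by \cite{ham}, after approximating the boundary values by smooth maps. It is smooth in the interior and takes values in a small ball about $q_0$. The functions $u_H(x(\lambda),\hat q(\lambda))$ are subharmonic, since $\beta_a$ is convex and $\ell$ is holomorphic. By Lemma \ref{touch}(2),
$$\psi(\lambda)=u(x(\lambda),\hat q(\lambda))$$
is subharmonic as well. By Step 2, $\psi(0)\geq\Phi_0$.

If $\eps\neq0$, we choose $h$ with $(h,h)=\eps$. On the boundary circle we then have $\psi\leq\Phi_0-\frac12\log(1+r^2)$, which is a contradiction.

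If $\eps=0$, then $\psi\leq\Phi_0$ on the boundary. Hence $\psi\equiv\Phi_0$ and $\hat q(0)=q_0$. Let $H$ stop $p_0$, with normal $a$. By (\ref{buse}) and the choice of $\zeta$, one of the normals $a_i$ is not proportional to $a$. Choose $h$ with $(h,a)=0$ and $(h,a_i)\neq0$. Then $\ell(x(\lambda))$ is constant, and Lemma \ref{touch}(2) shows that $\beta_a\circ\hat q$ has zero differential and non-positive Laplacian at $0$. By (\ref{buse}), $d\hat q=0$ at $0$. Since $\psi$ has a maximum at $0$, the covector $du_{H_i}\in\partial u(p_0)$ vanishes on $(\lambda h,0)$ for every $\lambda\in\C$. This means that $(h,a_i)=0$, a contradiction.
\end{proof}

\section{The span of the stopping hyperplanes}\label{span}

In this Section $\eps\leq0$. Let $S_x\subset W$ be the span of the normals of all hyperplanes which stop some probe $(x,w)$ with $w\in\T_x$. Put $K_x=S_x^\perp$. Note that $S_x=0$ exactly when $F(x,\cdot)\equiv0$.

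\begin{lem}\label{kernel}
\begin{enumerate}
\item $k\in K_x$ if and only if $F(x,\cdot)$ is locally constant along the complex direction $k$. The space $S_x$ does not change if $w$ is restricted to a subset of full measure of $\T_x$.
\item $K_x$ contains a causal vector of $x^\perp$.
\item A vector $y\in\T_x$ belongs to $K_x$ if and only if $F(x,y)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $k$ is orthogonal to the normals obtained from almost every $w$. Then the locally convex function $F(x,\cdot)$ has zero derivative along $\C k$ almost everywhere, so it is locally constant along $\C k$. Conversely, this invariance implies $k\in K_x$, by Lemma \ref{touch}(2) with $\varphi$ constant. This proves (1).

We claim that, if $w_j\in\T_x$ converge to $k$ and $F(x,w_j)\to0$, then $k\in K_x$. Let $H$ stop $(x,w)$, with normal $a$. Multiplying the $w_j$ by unit scalars and passing to a subsequence, we may assume that the projections of $w$ and $w_j$ to $x^\perp$ have purely imaginary hermitian product. The real lines $w+\R w_j$ and $w+\R k$ then lie in $\T_x$. On the first one $F(x,\cdot)$ is convex, with asymptotic slopes $\pm F(x,w_j)$. Hence
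$$F(x,w+tw_j)\leq F(x,w)+|t|F(x,w_j),$$
and in the limit $F(x,w+tk)\leq F(x,w)$. By Lemma \ref{touch}(2), the function $|(w,a)+t(k,a)|^2$ has non-positive second derivative at $t=0$. So $(k,a)=0$, as claimed.

Proposition \ref{inf} provides timelike vectors $w_j\in x^\perp$ of euclidean norm one with $F(x,w_j)\to0$. This gives (2). Taking $w_j=y$ gives one implication in (3). For the other, a normal $a$ of a hyperplane which stops $(x,y)$ has $(y,a)\neq0$.
\end{proof}

\begin{prop}\label{const}
The set $U\subset X$ on which $\dim S_x$ is maximal is open, and $S_x$ is locally constant on $U$.
\end{prop}

\begin{proof}
By Lemma \ref{kernel}(1) and the continuity of $F$, the graph of $x\mapsto K_x$ is closed. Hence $U$ is open. We first show that $K_x$ is locally Lipschitz on $U$.

Fix $x_0\in U$. Choose points $w_1,\dots,w_s$ at which $F(x_0,\cdot)$ is positive and differentiable, and whose stopping hyperplanes have normals forming a basis of $S_{x_0}$. For $x$ near $x_0$, let $a_i(x)$ be the normal of a hyperplane which stops $(x,w_i)$, scaled so that $(w_i,a_i(x))=F(x,w_i)$. Then $\re(\cdot,a_i(x))$ is a subgradient of $F(x,\cdot)$ at $w_i$. Hence $a_i(x)\to a_i(x_0)$ as $x\to x_0$, and the $a_i(x)$ form a basis of $S_x$. Let $k\in K_{x'}$ be a unit vector, with $x'$ near $x_0$. For all $\tau\in\C$ of a fixed small modulus,
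$$\re(\tau k,a_i(x))\leq F(x,w_i+\tau k)-F(x,w_i)\leq C|x-x'|,$$
because $F(x',w_i+\tau k)=F(x',w_i)$. Thus the distance from $k$ to $K_x$ is at most $C'|x-x'|$.

Let $k(x)$ be a local Lipschitz section of $K_x$. For almost every $x$, the section $k$ is differentiable at $x$, and $u=\log F$ has a second order Taylor expansion at $(x,w)$ for almost every $w$ with $F(x,w)>0$. Let $H$ stop such a probe, with normal $a$. The form $D^2u-D^2u_H$ is non-negative by Proposition \ref{semi}. Its value on the vector $(0,\tau k(x))$ is zero, since $u$ and $u_H$ are both constant in this direction. So this vector lies in its kernel. By (\ref{uH}), $D^2u_H$ has no mixed terms in $x$ and $w$. Therefore
$$D^2u\big((h,0),(0,\tau k(x))\big)=0\qquad(h\in W,\ \tau\in\C).$$
Expanding the identity
$$u\big(x+th,\,w+t\tau k(x+th)\big)=u(x+th,w)$$
to second order in $t$, we get $du(0,\tau\,dk(h))=0$ for all $\tau$. This means that $(dk(h),a)=0$. By Lemma \ref{kernel}(1), $dk(h)\in K_x$. The Lipschitz map $x\mapsto K_x$ has zero derivative almost everywhere, so it is locally constant.
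\end{proof}

\section{The proof of the main theorem}\label{cases}

We suppose that $M$ is incomplete and derive a contradiction in each case.

\subsection{The flat case}
By Lemma \ref{timelike}, $F\not\equiv0$. In signature $(m-1,1)$, a null vector orthogonal to a causal vector is proportional to it. So Lemma \ref{kernel}(2) gives $\dim S_x=1$ on $U$. Let $U_0$ be a component of $U$. On $U_0$ we have $S_x=\C a$ for a fixed null vector $a$. Put $z(x)=(x,a)$. The timelike vectors with a given value of $(w,a)$ form a convex set, so
\begin{equation}\label{delta}
F(x,w)=|(w,a)|/\delta(x)
\end{equation}
for a positive, locally Lipschitz function $\delta$ on $U_0$. At a point of differentiability, Proposition \ref{semi} gives $d\delta=d|z+b|$ for some $b\in\C$. Hence $|d\delta|\leq|dz|$. In particular $\delta$ is bounded on a segment in $U_0$, and the end of such a segment still has $F\not\equiv0$. Thus $U_0=X$, and $\Gamma$ preserves the line $\C a$.

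We claim that the segment $x+th$, $0\leq t\leq1$, lifts at $x$ for every $h\in a^\perp$. Choose $w$ with $(w,a)=\delta(x)/3$. Adding to $w$ a large negative multiple of $a$, we can assume that all the vectors $w+th$ are timelike. By (\ref{delta}), the points $x+w+th$ have lifts $x_t$, which depend continuously on $t$, and $\delta(x_t)\geq2\delta(x)/3$. So the discs of the probes $(x_t,w)$ lift the points $x_t-w=x+th$. This proves the claim.

It follows that $a^\perp$ acts on $X$ by translations, and $X\cong X_1\times a^\perp$. Here $X_1$ is a simply connected Riemann surface with a local biholomorphism $z:X_1\to\C$, and $\delta<\infty$ is the radius of the largest disc which lifts at a given point of $X_1$. Let $G$ be the Lie group of automorphisms of $X_1$ which cover complex affine maps of $\C$. It preserves the metric $|dz|/\delta$, so it acts properly. It contains the image of $\Gamma$, so it acts cocompactly. Its Lie algebra $\mathfrak g$ consists of affine vector fields. Let $\mathfrak t\subset\mathfrak g$ be the space of constant ones. Since $\delta<\infty$, we have $\dim_\R\mathfrak t\leq1$. There are three possibilities:
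\begin{enumerate}
\item $\dim\mathfrak t=1$. Then $z$ maps $X_1$ bijectively onto a strip or a half-plane. A subgroup of index at most two of $G$ preserves a boundary line.
\item $\mathfrak t=0\neq\mathfrak g$. Then $\mathfrak g$ is abelian, and its elements have a unique common zero in $\C$. This point is fixed by $G$.
\item $\mathfrak g=0$. Then $G$ is a discrete cocompact group of automorphisms of the plane or the disc. A subgroup $G'$ of finite index acts freely, and $X_1/G'$ is a closed surface with an affine structure, hence a torus. If $G'$ acted on $\C$ by translations, then $\delta$ would have a positive lower bound. Then $z$ would be a covering, contrary to $\delta<\infty$. So the abelian group $G'$ fixes a point of $\C$.
\end{enumerate}
In each case a subgroup of finite index of $\Gamma$ preserves a proper real affine subspace of $W$. The corresponding finite cover of $M$ contradicts the theorem of Goldman and Hirsch.

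\subsection{The case $\eps=-1$}
Again $F\not\equiv0$. We shall prove that $U=X$. Then $K_x$ is a fixed $\Gamma$-invariant subspace $K\neq W$, by Proposition \ref{const}. It is non-zero by Lemma \ref{kernel}(2). It is disjoint from $D(X)$, because $(x,a)\neq0$ for the normal $a$ of a hyperplane which stops $(x,w)$. This contradicts Lemma \ref{chern}.

Note first that, if $S_x=\C a$, then
\begin{equation}\label{one}
F(x,w)=|(w,a)|/|(x,a)|\qquad(w\in\T_x).
\end{equation}
Indeed, on the connected set $\T_x\setminus a^\perp$ the ratio of the two sides is continuous and takes only the values $0$ and $1$. If $\dim S_x=1$ on $U$, then (\ref{one}) extends by continuity to the closure of a component of $U$. That component is then closed, and $U=X$. From now on we assume that $\dim S_x\geq2$ on $U$.

\begin{lem}\label{noline}
If $x\in U$, then $F(x,y)>0$ for all $y\in\T_x$.
\end{lem}

\begin{proof}
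Suppose that $F(x,y)=0$. Then $y\in K_x$, and the line $x_t=x+ty$ lifts for all $t$. Fix $T>0$ and a convex open neighbourhood $V$ of $y$ which lies in $\T_{x_t}$ for all $t\in[0,T]$. For $w\in\T_x$ and a suitable unit scalar $\theta$, the ray $w+s\theta y$, $s\geq0$, lies in $\T_x$, and $F(x,\cdot)$ is constant on it. For large $s$ its points are multiples of points of $V$. Hence every complex direction along which $F(x,\cdot)|_V$ is locally constant belongs to $K_x$.

The set $I$ of $t\in[0,T]$ for which $F(x_t,\cdot)=F(x,\cdot)$ on $V$ is closed and contains $0$. For $t\in I$ we have $K_{x_t}\subset K_x$, so $x_t\in U$ and $K_{x_t}=K_x$. By Proposition \ref{const}, at points near $x_t$ all stopping hyperplanes have normals orthogonal to $y$. By Proposition \ref{semi}, $F$ is then locally invariant under translation of the base point along $y$. So $I$ is open, and $K_{x_T}=K_x$ for every $T>0$.

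Let $a,a'\in S_x$ be independent null vectors. They lie in $y^\perp$, which has signature $(m-1,1)$, so $(a,a')\neq0$. Thus $E=\mathrm{Span}\{a,a'\}^\perp$ has signature $(m-2,1)$, and $y\in K_x\subset E$. For large $T$, the projection of $x_T$ to $E$ is timelike. Then $K_x\cap x_T^\perp$ is positive definite, contrary to Lemma \ref{kernel}(2).
\end{proof}

\begin{lem}\label{plane}
For $x\in U$, we have $\dim S_x=2$.
\end{lem}

\begin{proof}
On a component of $U$ write $S=S_x$ and $K=K_x$. Let $Z=K\cap S$ be the radical of $K$. By Lemmas \ref{kernel} and \ref{noline}, the space $K\cap x^\perp$ contains a null vector but no timelike vector. So it is degenerate, for all $x$ in an open subset of $W$.

If $Z=0$, we can choose $x$ whose projection to $K$ is not isotropic, and then $K\cap x^\perp$ is non-degenerate. Hence $Z\neq0$, and we choose $x\notin Z^\perp$. Then $K=(K\cap x^\perp)+Z$, so the radical of $K\cap x^\perp$ is $Z\cap x^\perp$. This forces $\dim Z=2$. Now $S$ is spanned by null vectors of $Z^\perp$, and these lie in $Z$. Thus $S=Z$.
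\end{proof}

It remains to show that $X\setminus U$ is open. Let $x\notin U$, so that $\dim S_x\leq1$. By (\ref{one}), $F(x,y)=0$ for some $y\in\T_x$. At $x'=x+y$ we also have $F(x',y)=0$, so $x'\notin U$ by Lemma \ref{noline}. By (\ref{one}) again, there is a linear hyperplane $P$ with $y\in P$ and $x'\notin P$, such that $F(x',\cdot)=0$ on $P\cap\T_{x'}$. For $y'\in P$ near $y$, the line $x'+\C y'$ therefore lifts, and $x'-y'\notin U$ by Lemma \ref{noline}. The $\C^*$-orbits of the points $x'-y'$ fill a neighbourhood of $x$. Since $U$ is $\C^*$-invariant, we conclude that $U=X$.

\subsection{The case $\eps=1$}
If $m=2$, changing the sign of the metric reduces us to the case $\eps=-1$. So let $m\geq3$. We apply Proposition \ref{semi} to the probes $(x,w)$, with $x$ normalised and $w\in x^\perp$ timelike. Let $H$ be active at a probe $(x,v)$ with $(v,v)=-1$ and $f_x(v)>1$. Its normal can be written uniquely as $a=x+n$, with $n\in x^\perp$ and $(n,n)=-1$. We claim that
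\begin{equation}\label{support}
F(x,w)\geq|(w,n)|\qquad\text{for all timelike }w\in x^\perp .
\end{equation}
By continuity we may assume that $w\notin\mathrm{Span}\{v,n\}$. After multiplying $v$ and $w$ by unit scalars, $(v,n)$ and $(w,n)$ are negative. The segment $w_t$ from $v$ to $w$ is then timelike, and on it the affine function $\lambda(t)=-(w_t,n)$ satisfies $\lambda(t)>|(w_t,w_t)|^{1/2}$. The difference $F(x,w_t)-\lambda(t)$ vanishes at $t=0$, with non-negative derivative. It is convex near every point where it is non-negative. So it stays non-negative, which proves (\ref{support}).

The right side of (\ref{support}), for $(w,w)=-1$, is the hyperbolic cosine of the distance between $[w]$ and $[n]$ in $\Y_x$. By Proposition \ref{inf}, all the vectors $n$ which occur at $x$ span the same line $q_x$. Hence either $f_x\equiv1$, or
\begin{equation}\label{cosh}
f_x=\cosh\mathrm{dist}(\cdot,q_x).
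\end{equation}
Both conditions are closed in $x$. Since $M$ is incomplete, (\ref{cosh}) holds everywhere. As $F$ is locally Lipschitz where $f_x>1$, the map $x\mapsto q_x$ is locally Lipschitz.

We now show that $n$ itself is unique. Fix $x$ and $n_0\in q_x$ with $(n_0,n_0)=-1$. The space $E=\mathrm{Span}\{x,n_0\}^\perp$ is positive definite, of dimension $m-1\geq2$. For $h\in E$, let $g_t$ be the flow (\ref{transv}), based at $x$. Along a sequence $t\to0^+$ we can write
$$g_t^{-1}q_{g_tx}=[\,n_0+t\,\delta(h)+o(t)\,],\qquad\delta(h)\in E .$$
Let $v=n_0\cosh s+e\sinh s$, with $s>0$ and $e\in E$ of length one. Let $H$ be active at $(x,v)$, with $n=\theta n_0$. Along the curve $(g_tx,g_tv)$, the one-sided derivative of $u$ at $t=0$ is $-\tanh s\,\re(e,\delta(h))$, by (\ref{cosh}). The derivative of $u_H$ is $\tanh s\,\re(\theta e,h)$. Since $du_H\in\partial u$,
\begin{equation}\label{phase}
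-\re(e,\delta(h))\geq\re(\theta e,h).
\end{equation}
Add to (\ref{phase}) the same inequality for $-e$, with any $s'>0$ and any corresponding phase $\theta'$. We get $\re((\theta-\theta')e,h)\leq0$ for all $h$, so $\theta=\theta'$. Thus $\theta=\theta(e)$ depends only on $e$, and equality holds in (\ref{phase}). It follows that $e\mapsto\theta(e)e$ extends to a real linear endomorphism of $E$ which preserves every complex line. As $\dim E\geq2$, it is a scalar.

So exactly one vector $n=n(x)$ occurs at each $x$. It depends continuously on $x$, because a limit of stopping hyperplanes is active. It defines a continuous vector field without zeros on $M$, contrary to Lemma \ref{chern}. The proof of Theorem \ref{main} is complete.\\

\textbf{Proof of Corollary \ref{cor}:} By Theorem \ref{main} and Lemma \ref{timelike}, $M=\XX/\pi_1(M)$. If $\eps=1$, we use the argument of Calabi and Markus \cite{cm}. For timelike $v\in W$, the projective hyperplane $\mathbb P(v^\perp)$ is a compact subset of $\XX$, and it meets all its translates. So $\pi_1(M)$ is finite. This is impossible, since $\XX$ is not compact. If $\eps=0$, we apply the theorem of Grunewald and Margulis \cite{gm}: a properly discontinuous cocompact affine group, whose linear part lies in a reductive group of real rank one, is virtually polycyclic. \qed

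\section{Examples}

We end with examples for the two cases allowed by Corollary \ref{cor}, and with the limits of our result.\\

(i) {\it Flat manifolds.} On $\C^2$, with the hermitian form $dz_1\,d\bar z_2+dz_2\,d\bar z_1$, the isometries
$$(z_1,z_2)\mapsto(z_1+i\re(b)\,z_2+c,\ z_2+b),\qquad b,c\in\mathbb Z[i],$$
form a non-abelian discrete group, whose quotient is a Kodaira surface. Products with complex tori give flat examples in every dimension.\\

(ii) {\it Negative curvature.} For $m=2k+1$, the group $Sp(k,1)\subset U(2k,2)$ acts transitively on $\XX$, with compact stabilisers. Its torsion-free cocompact lattices give compact examples \cite{kob}.\\

(iii) {\it The role of the volume form.} The quotient of $\C^*\times\C$ by $z_1\mapsto2z_1$ and by a lattice of translations in $z_2$ is a compact incomplete affine surface. Its holonomy preserves the form in (i) only up to scale. The developing map omits exactly one null hyperplane. This is the configuration which the theorem of Goldman and Hirsch excludes in Section \ref{cases}.\\

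(iv) {\it Other Bochner-flat metrics.} We have not treated metrics which are not Einstein, nor the signatures $(p,q)$ with $p,q\geq2$. In those signatures an isometry can contract two complex directions, and the proof of Lemma \ref{balls} no longer produces hyperplanes.

\end{document}
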